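\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathcal X}
\newcommand{\Fl}{\mathcal F}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\ii}{\mathbf i}
\newcommand{\Prob}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\kk}{\mathsf k}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
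\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Quantum unique ergodicity for powerful levels in higher rank]{Unipotent invariance and quantum unique ergodicity for powerful levels in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider newforms of level $q$ on a division algebra of odd prime degree $n$ over $\Q$. We prove that their mass, pushed forward to the level one quotient of $\PGL_n(\R)$, equidistributes at the rate $(q/q_0)^{-\delta}\log 2q$, where $q_0$ is the radical of $q$. The bound holds for every type of ramification and is uniform in the archimedean component. In particular, there is a power saving for all powerful levels, and for self-dual newforms of every level.

No triple product formula is available in this setting. We show instead that the mass of a newform may be replaced by measures invariant under a large compact group of unipotent matrices. We combine this with a bound for the mass of a Hecke eigenfunction on a small set, which we prove using entropy and expansion in $\SL_n(\F_\ell)$.
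\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Fix an odd prime $n$, a central division algebra $B$ of degree $n$ over $\Q$, and a maximal order $\OO\subset B$. Write $d_B$ for the product of the primes at which $B$ ramifies. Let $G$ be the quotient of the algebraic group $B^\times$ by its center, let $K_p\subset G(\Q_p)$ be the image of $\OO_p^\times$, and put $K=\prod_pK_p$. We equip the compact space $[G]=G(\Q)\backslash G(\A)$ with its invariant probability measure $\mu$. By strong approximation,
\[
X:=[G]/K=\Gamma\backslash\PGL_n(\R),\qquad \Gamma=\OO^\times/\{\pm1\}.
\]

By a \emph{newform} we mean a unit vector $f$, in an infinite-dimensional irreducible subrepresentation $\pi$ of $L^2([G])$, that is a newvector at each prime $p\nmid d_B$ (see Section \ref{sec:localnot}). Nothing is required of $f$ at the other places. Its \emph{level} is $q=\prod_{p\nmid d_B}p^{c(\pi_p)}$, where $c(\pi_p)$ is the conductor exponent. For a continuous function $\phi$ on $X$, set
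\[
D_f(\phi):=\int_{[G]}|f|^2\phi\,d\mu-\int_{[G]}\phi\,d\mu .
\]

The level aspect of the quantum unique ergodicity problem of Rudnick and Sarnak \cite{RS} asks whether $D_f(\phi)\to0$ as $q\to\infty$. For classical holomorphic newforms this was conjectured by Kowalski, Michel and VanderKam \cite{KMV}. Building on the method of Holowinsky and Soundararajan \cite{HS}, Nelson \cite{N1} proved it for squarefree levels, and Nelson, Pitale and Saha \cite{NPS} proved it in general. The latter authors also discovered that a power of $q/q_0$ can be saved, where $q_0$ is the product of the primes dividing $q$. Hu \cite{Hu} extended this saving to further forms on $\GL(2)$.

In higher rank, the spaces $X$ are the setting in which Silberman and Venkatesh \cite{SV} extended Lindenstrauss's theorem \cite{Li}. Their result concerns non-degenerate sequences in the eigenvalue aspect, and it comes without a rate. In the level aspect, Brumley and Matz \cite{BM} and Brumley, Marshall, Matz and Peterson \cite{BMMP} have studied equidistribution on average over a spectral window. Here we treat individual forms. Call $q$ \emph{powerful} if $p^2\mid q$ whenever $p\mid q$.

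\begin{theorem}\label{thm:main}
Let $\phi$ be a continuous function on $X$. Then $D_f(\phi)\to0$ along every sequence of newforms whose levels are powerful and tend to infinity.
\end{theorem}

We deduce this from a quantitative statement, which carries the power saving of \cite{NPS} over to higher rank.

\begin{theorem}\label{thm:refined}
There is a constant $\delta>0$, depending only on $B$, such that for every newform $f$ of level $q$ and every $\phi\in C^1(X)$,
\[
D_f(\phi)\ll_B\|\phi\|_{C^1}\,(q/q_0)^{-\delta}\log 2q .
\]
\end{theorem}

Thus only the primes of conductor exponent exactly one fail to contribute a saving. This is a milder exception than it is for $\GL(2)$. A discrete series representation of $\GL_n(\Q_p)$ has exponent at least $n-1\geq2$, so Theorem \ref{thm:refined} applies, for instance, to forms that are Steinberg at a single large prime. Exponent one also never occurs when $f$ is \emph{self-dual}, by which we mean that the transfer of $\pi$ to $\GL_n$ is isomorphic to its contragredient. For such forms the problem is therefore solved at all levels.

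\begin{corollary}\label{cor:selfdual}
If $q$ is powerful, or if $f$ is self-dual and $q$ is arbitrary, then $D_f(\phi)\ll_B\|\phi\|_{C^1}\,q^{-\delta/3}$.
\end{corollary}

When $n=3$, this includes all adjoint lifts of classical newforms that transfer to $B^\times$.

\begin{remark}
The implied constants do not depend on the spectral parameter or the weight of $f$, and no unproved hypothesis is used. The factor $\log 2q$ appears because we cannot use Hecke operators at the primes dividing $q$. Part of the proof is by contradiction, and we do not give a numerical value for $\delta$.
\end{remark}

The rest of this introduction describes the two ingredients of the proof. Section \ref{sec:local} contains the local one. Section \ref{sec:global} contains the global one, together with the deduction of the results stated above.

\subsection{Unipotent invariance vs.\ triple products}
In \cite{NPS}, Ichino's formula expresses $|D_f(\phi)|^2$ in terms of an $L$-value and a local integral. The convexity bound is applied to the former, and the saving comes from the latter. For $n\geq3$ the local spaces of invariant trilinear forms are not one-dimensional, and no such formula is available.

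We use a symmetry instead. Since $\phi$ is $K$-invariant, $D_f(\phi)$ is unchanged when the newvector at $p$ is replaced by any unit vector in the irreducible representation of $K_p$ that it generates. We show that if $c=c(\pi_p)\geq3$, then one such vector is an eigenvector of the group
\[
U_R=\{1+tE_{1n}:t\in p^{-R}\Z_p\},\qquad R=\lfloor c/3\rfloor ,
\]
which reaches far outside $K_p$. An approximate version holds for $c=2$; see Proposition \ref{prop:local}. We may therefore replace $\phi$ by its average $\Phi$ under a large unipotent group.

If $n$ were $2$, this group would be a piece of a horocycle, and $\Phi$ would be uniformly close to a constant. For $n\geq3$ it is not horospherical. Decay of matrix coefficients shows only that $\Phi$ is close to a constant outside a set of polynomially small measure. It remains to show that an eigenfunction cannot concentrate on that set.

\subsection{Mass on small sets}
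Fix a left-invariant Riemannian metric on $G(\R)$. The \emph{$r$-neighborhood} of a set $E\subset[G]$ is the union of its right translates by the ball of radius $r$ about the identity in $G(\R)$. For $Q$ coprime to $d_B$, let $K(Q)\subset K$ be the principal congruence subgroup. A function on $[G]$ is an \emph{eigenfunction at} a prime $\ell\nmid d_B$ if it is $K_\ell$-invariant and is an eigenvector of the spherical Hecke algebra at $\ell$.

\begin{theorem}\label{thm:small}
For each $\eta\in(0,1]$ there is $\delta_1>0$ with the following property. Let $M\geq Q\geq1$ with $(Q,d_B)=1$. Let $E\subset[G]$ be a $K(Q)$-invariant Borel set whose $2/M$-neighborhood has measure at most $M^{-\eta}$. Let $F\in L^2([G])$ be an eigenfunction at all but at most $M^{\delta_1}$ primes. Then
\[
\int_E|F|^2\,d\mu\ll_{B,\eta}M^{-\delta_1}\|F\|_2^2 .
\]
\end{theorem}

Bourgain and Lindenstrauss \cite{BL} and Silberman and Venkatesh \cite{SV} proved bounds of this shape for thin tubes around pieces of orbits of subgroups. We need to allow sets with no known geometric structure.

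\subsection{A sketch of the proof}
Suppose that $F$ has substantial mass on $E$. Join the points of $[G]$ to their Hecke neighbors at many primes $\ell\asymp L$, where $L$ is a small power of $M$. By the eigenvalue equation, the part of this graph near $E$ has operator norm as large as the Ramanujan conjecture allows. The Ramanujan conjecture is known on average over $\ell$, so this part of the graph is extremal.

We use extremality through the commutativity of the Hecke correspondences. A path in the graph can be reordered, and the reordered path must again be extremal. By maximizing a conditional entropy, we obtain a random commuting square whose two edges at each corner are nearly independent.

Now an edge at the prime $\ell$ determines a flag over $\F_\ell$ at each of its ends. The independence means that the distribution of this flag is preserved by transport along edges at the other primes. Transport along long paths is by a Zariski-dense family of elements of $G(\Q)$, because $G$ has no large proper subgroups. Such a family expands modulo most primes. The flags at both ends must then be nearly uniform, which requires more entropy than an extremal edge has.

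\subsection{Further remarks}
The representation of $K_p$ generated by a newvector was identified by Humphries \cite{Hum}. The idea of passing to localized $p$-adic vectors with extra invariance comes from work of Nelson \cite{N2} and of Hu, Nelson and Saha \cite{HNS} on $\GL(2)$. Our choice between two Hecke operators is the amplification device of Iwaniec and Sarnak \cite{IS}. The construction of the square is modelled on Petridis's proof \cite{Pe} of Pl\"unnecke's inequality, and on the entropy inequality of Kaimanovich and Vershik \cite{KV}. The expansion argument is that of Bourgain and Gamburd \cite{BG}. Breuillard and Gamburd \cite{BrG} observed that it becomes uniform in the generators after a few primes are discarded.

We obtain nothing for squarefree $q$. We also do not treat composite $n$ or the split group $\GL_n$. The hypotheses on $B$ give compactness, exclude the non-tempered residual spectrum, and restrict the subgroups of $G$, and we use all three consequences.

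\section{Local calculations}\label{sec:local}

\subsection{Notation and preliminaries}\label{sec:localnot}
In this section $K=\GL_n(\Z_p)$, and $\pi$ is a generic irreducible unitary representation of $\GL_n(\Q_p)$ with trivial central character. Put
\[
K_0(j)=\{k\in K:k_{ni}\in p^j\Z_p\text{ for all }i<n\}.
\]
By \cite{JPSS}, the least $j$ for which $\pi$ has a nonzero $K_0(j)$-fixed vector is the conductor exponent $c=c(\pi)$, and the $K_0(c)$-fixed vectors form a line. These are the \emph{newvectors}. Let $v$ be a unit newvector.

Fix a character $\psi$ of $\Q_p$ with kernel $\Z_p$. For $t\in\Q_p$, a row vector $z\in\Q_p^{n-1}$, and $A\in\GL_{n-1}(\Z_p)$, write
\[
u(t)=1+tE_{1n},\qquad \bar u(z)=\begin{bmatrix}1&0\\ z&1\end{bmatrix},\qquad m(A)=\begin{bmatrix}A&0\\0&1\end{bmatrix},
\]
and let $U_R=u(p^{-R}\Z_p)$. We write $[w]$ for the orthogonal projection onto the line through a nonzero vector $w$. For an operator $\rho$ of finite rank, we put $\rho^K=\int_K\pi(k)\rho\pi(k)^{-1}\,dk$.

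\subsection{Statement of results}

\begin{proposition}\label{prop:local}
Suppose that $c\geq2$, and put $R=\max(1,\lfloor c/3\rfloor)$. There are positive semidefinite operators $\rho',\rho''$ of finite rank on $\pi$ such that $\rho'$ commutes with $U_R$ and
\[
[v]^K=(\rho'-\rho'')^K,\qquad \tr\rho'\leq3,\qquad \tr\rho''\leq4p^{-R}.
\]
If $c\geq3$, we may take $\rho''=0$.
\end{proposition}

\subsection{A localized vector}
Note that $1\leq R\leq c/2$. Let $J$ be the group of $k\in K$ satisfying
\[
k_{ni}\in p^{c-R}\Z_p\ \ (i<n),\qquad k_{i1}\in p^R\Z_p\ \ (i>1),\qquad k_{11}\equiv k_{nn}\pmod{p^R}.
\]
For $k,k'\in J$ we have
\[
(kk')_{n1}\equiv k_{n1}k'_{nn}+k_{nn}k'_{n1}\pmod{p^c},\qquad (kk')_{nn}\equiv k_{nn}k'_{nn}\pmod{p^R}.
\]
Hence $\chi(k)=\psi(p^{-c}k_{n1}/k_{nn})$ is a character of $J$. Let $W\subset\pi$ be its eigenspace.

\begin{lemma}\label{lem:line}
The space $W$ is a line. If $w$ spans it, then $[w]^K=[v]^K$.
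\end{lemma}

\begin{proof}
Let $\bar U=\bar u(p^{c-R}\Z_p^{n-1})$. Decompose $v=\sum_yv_y$, where $y$ runs over column vectors in $(\Z/p^R)^{n-1}$ and $\bar u(z)\in\bar U$ acts on $v_y$ by $\psi(p^{-c}zy)$. The sum of the $v_y$ with $y\equiv0\pmod p$ is the average of $v$ over $\bar u(p^{c-1}\Z_p^{n-1})$. Since $c\geq2$, this is also its average over $K_0(c-1)$, which vanishes. So only primitive $y$ occur. We have $m(A)v_y=v_{Ay}$, so the remaining components are all $K$-translates of $w:=v_{y_0}$, where $y_0=(1,0,\dots,0)^t$. Averaging $[v]$ first over $\bar U$ and then over $K$ gives $[v]^K=[w]^K$.

We have $J=\bar U\cdot(J\cap K_0(c))$, and $\chi$ is trivial on the second factor. Thus $w$ is the orthogonal projection of $v$ to $W$. Suppose that $w'\in W$ is orthogonal to $w$, and hence to $v$. Since $K_0(c)=m(\GL_{n-1}(\Z_p))\cdot(J\cap K_0(c))$, the integral $\int m(A)w'\,dA$ is the projection of $w'$ to $\C v$, which is zero. On the other hand, $m(A)w'$ transforms under $\bar U$ by the character indexed by $Ay_0$, and $m(A)\in\ker\chi$ when $Ay_0=y_0$. The $y_0$-component of the integral is therefore a positive multiple of $w'$. It follows that $w'=0$.
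\end{proof}

\subsection{The proof}
\emph{The case $c\geq3$.} Here $c\geq3R$. Let $k\in J$ and $t\in p^{-R}\Z_p$. The matrix $k'=u(t)ku(-t)$ differs from $k$ only in the entries
\[
k'_{1i}=k_{1i}+tk_{ni}\ \ (i<n),\qquad k'_{in}=k_{in}-tk_{i1}\ \ (i>1),
\]
\[
k'_{1n}=k_{1n}+t(k_{nn}-k_{11})-t^2k_{n1}.
\]
These are integral, and $tk_{n1}\in p^R\Z_p$. Hence $k'\in J$ and $\chi(k')=\chi(k)$. It follows that $U_R$ preserves the line $W$, and we take $\rho'=[w]$.

\medskip
\emph{The case $c=2$.} Embed $\GL_2$ in the rows and columns $1$ and $n$. Let $a=\diag(p,1,\dots,1)$, and put $\iota(g)=a^{-1}ga$ for $g\in\GL_2(\Z_p)$. The image of $\iota$ contains $U_1$.

Let $J_0=\ker\chi$. Then $aJ_0a^{-1}$ consists of the elements of $K$ whose first and last rows agree modulo $p$ with those of a scalar matrix. This group is normalized by $\GL_2(\Z_p)$, and it contains the elements of $\GL_2(\Z_p)$ that are scalar modulo $p$. So $\iota$ makes the finite-dimensional space $\pi^{J_0}$ a representation of $\PGL_2(\F_p)$. In it, $W$ is the eigenspace for a nontrivial character of the lower unipotent subgroup $\bar N$.

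Being a line, $W$ lies in a single irreducible summand $V$. The orthogonal complement of $V^{\bar N}$ in $V$ is the orthogonal sum of $p-1$ translates of $W$ by diagonal matrices, and these matrices lie in $K$. Also $\dim V^{\bar N}\leq2$, as for any irreducible representation of $\GL_2(\F_p)$. We take for $\rho'$ and $\rho''$ the projections onto $V$ and $V^{\bar N}$, each divided by $p-1$. This proves Proposition \ref{prop:local}.\qed

\section{Proof of Theorem \ref{thm:refined}}\label{sec:global}

\subsection{Background and notations}\label{sec:background}
From now on, implied constants may depend on $B$ and $\eta$.

\subsubsection*{The spectrum}
The one-dimensional subrepresentations of $L^2([G])$ are given by characters of order dividing $n$, composed with the reduced norm. Let $\sigma$ be any other irreducible subrepresentation. By the Jacquet--Langlands correspondence \cite{Ba}, it transfers to the discrete spectrum of $\GL_n$, with the same components at $\infty$ and at all $p\nmid d_B$. Since $n$ is prime, the transfer is cuspidal \cite{MW}. In particular these components are generic.

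Let $C(\sigma)$ be the analytic conductor of the transfer, and let $\lambda_\sigma(\ell)$ be the sum of the Satake parameters at an unramified prime $\ell$. Put $\alpha=1/(n^2+1)$. By \cite{LRS} and \cite[Lemmas 2.1 and 2.3]{ST}, for $L\geq 2$,
\begin{equation}\label{eq:RS}
|\lambda_\sigma(\ell)|\leq n\ell^{1/2-\alpha},\qquad
\sum_{L\leq\ell\leq2L}|\lambda_\sigma(\ell)|^2\ll L\Bigl(1+\frac{\log C(\sigma)}{\log L}\Bigr).
\end{equation}
If $\sigma$ has a nonzero $K(Q)$-fixed vector, its finite conductor divides $(Qd_B)^n$. Its archimedean conductor is bounded polynomially in terms of its infinitesimal character. Finally, since $n\geq3$, the bound of \cite{Oh} for the spherical function $\omega_p$ of an unramified component $\sigma_p$ gives
\begin{equation}\label{eq:oh}
|\omega_p(u(t))|\leq(1+2j)p^{-j}\qquad(|t|_p=p^j\geq1).
\end{equation}

\subsubsection*{Hecke operators and flags}
For $\ell\nmid d_B$ we use double cosets $S_\ell$ of two types, each with two numerical invariants:
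\[
\begin{array}{llll}
\text{Type 1:}&S_\ell=K_\ell\diag(\ell,1,\dots,1)K_\ell,&\kappa=n-1,&m=n-1;\\[2pt]
\text{Type 2:}&S_\ell=K_\ell\diag(\ell,1,\dots,1,\ell^{-1})K_\ell,&\kappa=2n-2,&m=2n-3.
\end{array}
\]
Let $A_\ell F(g)=\sum_{s\in S_\ell/K_\ell}F(gs)$, a sum of $\asymp\ell^\kappa$ terms. The norm of $A_\ell$ on square-summable functions on $G(\Q_\ell)/K_\ell$ is $O(\ell^{\kappa/2})$. If $A$ is the operator of Type 1, then that of Type 2 is $AA^*-(\ell^n-1)/(\ell-1)$. Writing the eigenvalue of $A_\ell$ on a square-integrable eigenfunction as $\ell^{\kappa/2}t(\ell)$, we therefore have
\begin{equation}\label{eq:eigen}
t(\ell)=\lambda(\ell)\quad\text{or}\quad t(\ell)=|\lambda(\ell)|^2-(1+\ell^{-1}+\dots+\ell^{1-n}),
\end{equation}
according to the type. Thus $|t(\ell)|\geq1/2$ for at least one type.

A coset in $S_\ell/K_\ell$ or $S_\ell^{-1}/K_\ell$ is a homothety class of lattices, and its position relative to $\Z_\ell^n$ determines a \emph{flag} in $\F_\ell^n$, equivariantly for $K_\ell$. For Type 1 the flag is a hyperplane or a line, respectively. For Type 2 it is a line together with a hyperplane containing it. In each case $G(\F_\ell)$ acts transitively on the set $\Fl_\ell$ of such flags, and $|\Fl_\ell|\asymp\ell^m$. Since $n\geq3$, both types satisfy
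\begin{equation}\label{eq:hm}
h:=1+\kappa/2\leq m .
\end{equation}

\subsubsection*{Finite groups}
We quote two facts, valid for large primes $\ell$.
\begin{enumerate}
\item[(G1)] For each $\eps>0$ there is $\delta_0=\delta_0(n,\eps)>0$ as follows. Suppose that a nonnegative measure on $\SL_n(\F_\ell)$ has mass at most $1$, and gives mass at most $\ell^{-\eps}$ to each coset of each proper subgroup. Then it has operator norm at most $\ell^{-\delta_0}$ in each nontrivial irreducible unitary representation.
\item[(G2)] There is $D=D(n)$ such that each proper subgroup of $\SL_n(\F_\ell)$ lies in the zero set of a nonzero form of degree $D$ over $\F_\ell$ in the matrix entries.
\end{enumerate}
The first is the Bourgain--Gamburd theorem \cite{BG} in its general form. It follows from the product theorem \cite{BGT,PS} by $L^2$-flattening \cite[\S3]{Va} and the multiplicity argument of \cite{SX}. (One may first add a multiple of the uniform measure to make the mass equal to $1$.) The second follows from \cite[Theorems B and C]{No}, as in \cite[\S2]{Va}. Indeed, a proper subgroup has a subgroup of bounded index that preserves a nonzero proper subspace of $\mathfrak{sl}_n(\F_\ell)$. A nonzero matrix coefficient of the adjoint representation vanishes on that subgroup, and we multiply boundedly many translates of it.

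\subsection{Proof of Theorem \ref{thm:refined}, modulo Theorem \ref{thm:small}}
We may assume that $\phi$ has mean zero and that $\|\phi\|_{C^1}\leq1$. For an integer $T=\prod p^{R_p}$ coprime to $d_B$, let $U(T)=\prod_{p\mid T}U_{R_p}$.

\begin{lemma}\label{lem:invariant}
There is $\delta_2\in(0,1]$, depending only on $B$, with the following property. Let $\nu=\sum_i|F_i|^2\mu$ be a finite sum, where each $F_i$ is an eigenfunction at all $\ell\nmid qd_B$. If $\nu$ is $U(T)$-invariant, then
\[
\nu(\phi)\ll\nu(1)\,T^{-\delta_2}\log2q.
\]
\end{lemma}

\begin{proof}
We may assume that $T$ is large. Let $\Phi$ be the average of $\phi$ over $U(T)$, so that $\nu(\phi)=\nu(\Phi)$. The only $K$-invariant one-dimensional representation is the trivial one. Hence the spectral decomposition of $\phi$ and \eqref{eq:oh} give
\[
\|\Phi\|_2^2=\int_{U(T)}\langle u\phi,\phi\rangle\,du\leq\prod_{p\mid T}\sum_{j=0}^{R_p}p^{j-R_p}(1+2j)p^{-j}\ll T^{-1/2}.
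\]
The function $\Phi$ is $K(T^2)$-invariant, and it has bounded derivatives along $G(\R)$. Put $M=Q=T^2$ and $E=\{|\Phi|>T^{-1/8}\}$. On the $2/M$-neighborhood of $E$ we have $|\Phi|>T^{-1/8}/2$, so this neighborhood has measure $O(M^{-1/8})$.

Apply Theorem \ref{thm:small} to each $F_i$, with $\eta=1/9$. If $qd_B$ has at most $M^{\delta_1}$ prime factors, we obtain
\[
|\nu(\Phi)|\leq T^{-1/8}\nu(1)+\nu(E)\ll(T^{-1/8}+M^{-\delta_1})\nu(1).
\]
Otherwise $\log2q\gg M^{\delta_1}$, and the trivial bound suffices.
\end{proof}

Now let $f\in\pi$ be a newform. Put $T=\prod_{p^2\mid q}p^{R_p}$, with $R_p$ as in Proposition \ref{prop:local}. Since $R_p\geq(c(\pi_p)-1)/4$, we have $T\geq(q/q_0)^{1/4}$.

To an operator $\sum_ic_i[F_i]$ on $\pi$, with the $F_i$ unit vectors, attach the measure $\sum_ic_i|F_i|^2\mu$. This assignment is well defined, linear and $G(\A)$-equivariant. The value of the measure at $\phi$ therefore depends only on the $K$-average of the operator. Write $[f]=[f_0]\otimes\bigotimes_{p\mid T}[v_p]$, replace each $[v_p]$ by $\rho_p'-\rho_p''$, and expand. We find that
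\[
D_f(\phi)=\sum_{\substack{T=T'T''\\ (T',T'')=1}}\pm\,\nu_{T'}(\phi),
\]
where $\nu_{T'}$ is a $U(T')$-invariant measure of the kind in Lemma \ref{lem:invariant}. Its mass is at most $4^{\omega(T)}/T''$, where $\omega(T)$ is the number of primes dividing $T$. Consequently
\[
D_f(\phi)\ll8^{\omega(T)}T^{-\delta_2}\log2q\ll T^{-\delta_2/2}\log 2q,
\]
which is Theorem \ref{thm:refined}.\qed

\subsection{The Hecke graph}\label{sec:graph}
We turn to Theorem \ref{thm:small}, and suppose that it fails for some $\eta$. Then there is a sequence of data $(M,Q,E,F)$ with $M\to\infty$ and $\|F\|_2=1$, such that $F$ is an eigenfunction at all but $M^{o(1)}$ primes and has mass at least $M^{-o(1)}$ on $E$. All asymptotic notation now refers to this sequence, and we pass to subsequences freely. Put
\[
L=M^{\eta/(20n)}.
\]
By \eqref{eq:eigen}, we can fix a type and a set $\PP$ of $\gg L/\log L$ primes $\ell\in[L,2L]$, with $\ell\nmid Qd_B$ and $\ell\not\equiv1\pmod n$, at which $F$ is an eigenfunction and $|t(\ell)|\geq1/2$. The congruence condition ensures that $G(\F_\ell)\cong\SL_n(\F_\ell)$.

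\subsubsection*{Cells}
Using a maximal $1/M$-separated set, partition $X$ into Borel sets of diameter at most $2/M$, each containing a ball of radius $1/(2M)$. Lift each of them isometrically to a set $Y$ inside a fixed compact subset of $G(\R)$. The sets $Y\times kK(Q)$, with $k\in K/K(Q)$, partition a fundamental domain for $G(\Q)$ in $G(\A)$. We call their $G(\Q)$-translates \emph{tiles} and their images in $[G]$ \emph{cells}. Thus a tile has a real part and a finite part, the latter being a coset of $K(Q)$.

Let $\XX$ be the set of cells, and let $C_x$ be the tile above $x\in\XX$ in the fundamental domain. We have $|\XX|=L^{O(1)}$, and each cell has measure $\asymp1/|\XX|$. We replace $E$ by the union of the cells that meet it. This union has measure at most $M^{-\eta}$.

\subsubsection*{Edges}
An \emph{edge} $e$ at the prime $\ell=\ell(e)\in\PP$ is a $G(\Q)$-orbit of ordered pairs of tiles whose real parts are at distance at most $10/M$, and whose finite parts $gK(Q)$, $g'K(Q)$ satisfy $g^{-1}g'\in S_\ell K(Q)$. It runs from the cell $x$ of the first tile to the cell $y$ of the second. We call it \emph{strict} if the real parts intersect. We will often use that only $O(1)$ tiles with a given finite part have real part within $O(1/M)$ of a given point.

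Each edge has a unique representative $(C_x,\gamma C_y)$, where $\gamma=\gamma(e)\in G(\Q)$. This element lies in $S_\ell$, in $K_p$ for all $p\neq\ell$, and in a fixed compact subset of $G(\R)$. The \emph{flags of $e$} at its start and at its end are the flags of $\gamma K_\ell$ and $\gamma^{-1}K_\ell$, respectively.

Let $Z$ be the set of cells that can be reached from $E$ along at most three edges, traversed in either direction. Its measure is
\begin{equation}\label{eq:Z}
\ll M^{-\eta}L^{3(\kappa+1)}\leq L^{-14n}.
\end{equation}

\begin{lemma}\label{lem:norm}
For nonnegative functions $a$, $b$ and $b_\ell$ $(\ell\in\PP)$ on $\XX$, all supported on $Z$, we have
\begin{align}
\sum_{e:x\to y}a(x)b(y)&\ll L^{h}\|a\|\,\|b\|,\label{eq:norm1}\\
\sum_{e:x\to y}a(x)b_{\ell(e)}(y)&\ll L^{h-\alpha}\|a\|\Bigl(\sum_\ell\|b_\ell\|^2\Bigr)^{1/2},\label{eq:norm2}
\end{align}
where the norms are Euclidean. The same holds with $x$ and $y$ interchanged in the summands.
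\end{lemma}

\begin{proof}
For each cell $x$, choose a smooth $K(Q)$-invariant function $\beta_x:[G]\to[0,1]$. We take it to be $1$ on the $20/M$-neighborhood of $x$, to be supported on the $30/M$-neighborhood, and to have derivatives of order $j$ of size $O_j(M^j)$. Put $\tilde a=\sum_xa(x)\beta_x$, so that $\|\tilde a\|_2^2\asymp\|a\|^2/|\XX|$, and define $\tilde b$, $\tilde b_\ell$ likewise. The left side of \eqref{eq:norm2} is $\ll|\XX|\sum_\ell\langle A_\ell\tilde b_\ell,\tilde a\rangle$, and similarly for \eqref{eq:norm1}. So it suffices to show that
\begin{equation}\label{eq:spec}
\Bigl\|\sum_\ell A_\ell^*\tilde a\Bigr\|_2\ll L^h\|\tilde a\|_2,\qquad\sum_\ell\|A_\ell^*\tilde a\|_2^2\ll L^{2h-2\alpha}\|\tilde a\|_2^2 .
\end{equation}

We split the spectral decomposition of $\tilde a$ into three parts. First, there are $L^{o(1)}$ one-dimensional representations fixed by $K(Q)$. By \eqref{eq:Z}, the projection of $\tilde a$ to them has norm at most $L^{-7n+o(1)}\|\tilde a\|_2$. Next, fix generators of degree at most $n$ for the center of the universal enveloping algebra. Each maps $\tilde a$ to a function of norm $O(M^n\|\tilde a\|_2)$. So the projection of $\tilde a$ to those $\sigma$ on which some generator has eigenvalue exceeding $M^{2n}$ in modulus has norm $O(M^{-n}\|\tilde a\|_2)$. For these two parts, the trivial bound $\sum_\ell\|A_\ell\|\ll L^{2n}$ is enough.

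Each remaining $\sigma$ has $\log C(\sigma)\ll\log L$. By \eqref{eq:RS} and \eqref{eq:eigen},
\[
\sum_{\ell\in\PP}|t_\sigma(\ell)|\ll L,\qquad\max_{\ell\in\PP}|t_\sigma(\ell)|\ll L^{1-2\alpha}.
\]
This proves \eqref{eq:spec}. The argument is unchanged with $A_\ell$ in place of $A_\ell^*$.
\end{proof}

\subsection{Extremal edges}
All random variables below take $L^{O(1)}$ values, and all logarithms are to base $L$. We write $\HH$ for entropy and $\II$ for mutual information. We write $\ii(V\mid W)$ for the random variable $-\log\Prob(V\mid W)$, whose mean is $\HH(V\mid W)$. The symbol $\approx$ means equality up to $o(1)$, and ``with high probability'' means with probability $1-o(1)$.

We use three elementary facts. Conditioning on an event of high probability changes entropies by $o(1)$. If $W$ determines $V$ up to $O(1)$ possibilities, then $\HH(V\mid W)\approx0$. Finally, if $\II(V;V'\mid W)\approx0$, then
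\begin{equation}\label{eq:info}
\ii(V\mid W)-\ii(V\mid V',W)\to0\quad\text{in probability}.
\end{equation}
Indeed, this difference has mean $o(1)$, and for every $r>0$ it is less than $-r$ with probability at most $L^{-r}$.

For a random edge $e:x\to y$ with both ends in $Z$, put
\[
\Psi(e)=\HH(e\mid x)+\HH(e\mid y)=2\HH(e)-\HH(x)-\HH(y).
\]
We call $e$ \emph{extremal} if $\Psi(e)\geq2h-o(1)$. We call it \emph{admissible} if, in addition, it is always strict and always starts in $E$.

\begin{lemma}\label{lem:extremal}
Every random edge with both ends in $Z$ satisfies $\Psi(e)\leq2h+o(1)$. If $e$ is extremal, then $\ii(e\mid x)+\ii(e\mid y)\to2h$ in probability, and with high probability
\[
\ii(\ell(e)\mid x)\geq\alpha,\qquad\ii(\ell(e)\mid y)\geq\alpha .
\]
\end{lemma}

\begin{proof}
Let $\Theta=\ii(e\mid x)+\ii(e\mid y)$. Taking $a(x)=\Prob(x)^{1/2}$ and $b(y)=\Prob(y)^{1/2}$ in \eqref{eq:norm1} gives $\EE\,L^{\Theta/2}\ll L^h$. Hence the positive part of $\Theta-2h$ has mean $o(1)$. This implies the first two assertions.

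Taking $b_\ell(y)=\Prob(y,\ell)^{1/2}$ in \eqref{eq:norm2} shows in the same way that, with high probability,
\[
\ii(e\mid x)+\ii(e\mid y,\ell(e))\leq2h-2\alpha+o(1).
\]
The left side is $\Theta-\ii(\ell(e)\mid y)$, which gives the bound at $y$. The bound at $x$ is symmetric.
\end{proof}

\begin{lemma}\label{lem:exists}
An admissible random edge exists.
\end{lemma}

\begin{proof}
Let $\theta(x)$ be the $L^2$-norm of $F$ on the cell $x$, so that $\sum_x\theta(x)^2=1$. For $\ell\in\PP$, write $C_x=C^{(\ell)}\times K_\ell$. Each set $C^{(\ell)}\times sK_\ell$, with $s\in S_\ell/K_\ell$, is covered by tiles that form strict edges with $C_x$. The eigenvalue equation and the triangle inequality therefore give
\[
\sum_{\substack{e:x\to y\text{ strict}\\ \ell(e)=\ell}}\theta(y)\geq\tfrac12L^{\kappa/2}\theta(x).
\]
Choose a cell $x$ in $E$ with probability proportional to $\theta(x)^2$. Then choose $\ell\in\PP$ uniformly, and choose an edge in the above sum with probability proportional to $\theta(y)$. Since $E$ carries mass $L^{-o(1)}$, we have $\Prob(e)\leq L^{-h+o(1)}\theta(x)\theta(y)$. Gibbs' inequality gives $-\EE\log\theta(x)^2\geq\HH(x)$, and the same for $y$. Hence $2\HH(e)\geq2h+\HH(x)+\HH(y)-o(1)$.
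\end{proof}

\begin{proposition}\label{prop:square}
Along a subsequence, there are jointly distributed extremal edges
\[
e_1:x_0\to x_1,\qquad e_1':x_0'\to x_1',\qquad r_0:x_0\to x_0',\qquad r_1:x_1\to x_1'
\]
with $\ell(e_1)=\ell(e_1')\neq\ell(r_0)=\ell(r_1)$ and $\gamma(e_1)\gamma(r_1)=\gamma(r_0)\gamma(e_1')$, such that
\begin{equation}\label{eq:corners}
\II(r_j;e_1\mid x_j)\approx0,\qquad\II(r_j;e_1'\mid x_j')\approx0\qquad(j=0,1).
\end{equation}
\end{proposition}

\begin{proof}
Let $s$ be the supremum of $\limsup\HH(e\mid x)$ over all admissible edges along all subsequences. By Lemma \ref{lem:exists} and a diagonal argument, we may pass to a subsequence on which some admissible $e$ has $\HH(e\mid x)\to s$. Form a Markov chain of three copies of $e$,
\[
x_0\xrightarrow{\ e_1\ }x_1\xleftarrow{\ e_2\ }x_2\xrightarrow{\ e_3\ }x_3 .
\]
That is, $e_2$ is independent of $e_1$ given $x_1$, and $e_3$ is independent of $(e_1,e_2)$ given $x_2$. Write $\ell_j=\ell(e_j)$. By Lemma \ref{lem:extremal}, we have $\ell_3\notin\{\ell_1,\ell_2\}$ with high probability, and we condition on this event.

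Lift the chain to tiles $C_0,C_1,C_2,C_3$, with $C_0=C_{x_0}$. Choose a point $g_\infty$, depending only on $e_1$, in the real parts of both $C_0$ and $C_1$. For $j=0,1$, take the finite part of $C_j$ and replace its $\ell_3$-component by that of $C_3$. Let $C_j'$ be the tile with this finite part whose real part contains $g_\infty$, and let $x_j'$ be its cell. We obtain a ladder of edges with ends in $Z$:
\[
\begin{array}{ccccc}
x_0&\xrightarrow{\ e_1\ }&x_1&\xleftarrow{\ e_2\ }&x_2\\[2pt]
\ \downarrow r_0&&\ \downarrow r_1&&\ \downarrow e_3\\
x_0'&\xrightarrow{\ e_1'\ }&x_1'&\xleftarrow{\ e_2'\ }&x_3.
\end{array}
\]
Here $r_0$ is strict, and $e_2'$ is an edge because $g_\infty$ is within $4/M$ of the real part of $C_3$. The relation between the elements $\gamma(\cdot)$ holds because the left square lifts to a square of tiles.

There are three paths from $x_0$ to $x_3$, namely $(e_1,e_2,e_3)$, $(e_1,r_1,e_2')$ and $(r_0,e_1',e_2')$. Each determines all six finite parts, and so determines the ladder up to $O(1)$ possibilities. For any such path $(p_1,p_2,p_3)$, with inner vertices $y_1,y_2$, the chain rule gives
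\[
2\HH(p_1,p_2,p_3)-\HH(x_0)-\HH(x_3)=\sum_{j=1}^3\Psi(p_j)-2\II(p_1;p_2\mid y_1)-2\II(p_1,p_2;p_3\mid y_2).
\]
For the first path this is $6h+o(1)$, so the same holds for the other two. By Lemma \ref{lem:extremal}, every edge of the ladder is extremal, and
\begin{equation}\label{eq:markov}
\II(r_1;e_1\mid x_1)\approx0,\qquad\II(r_0;e_1'\mid x_0')\approx0 .
\end{equation}

In particular $r_0$ is admissible. The maximality of $s$ now gives
\[
s\approx\HH(e_3\mid e_1,e_2)\approx\HH(r_0\mid e_1,e_2)\leq\HH(r_0\mid e_1)\leq\HH(r_0\mid x_0)\leq s+o(1).
\]
Hence $\II(r_0;e_1\mid x_0)\approx0$. By \eqref{eq:markov}, we also have
\[
\HH(r_1\mid x_1)\approx\HH(r_1\mid e_1)\approx\HH(r_0\mid e_1)\approx s.
\]
Using the extremality of $r_0$ and $r_1$, and \eqref{eq:markov} once more, we conclude that
\[
\HH(r_1\mid x_1')\approx2h-s\approx\HH(r_0\mid x_0')\approx\HH(r_0\mid e_1')\approx\HH(r_1\mid e_1').
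\]
This is the last of the four relations \eqref{eq:corners}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:small}, modulo technicalities}
The following statement is proved in Section \ref{sec:technical}.

\begin{proposition}\label{prop:flags}
Let $e:x\to y$ be an extremal random edge. Let $\zeta=(\ell,z)$ be a random pair with $\ell\in\PP\setminus\{\ell(e)\}$ and $z\in\Fl_\ell$, and put $\zeta'=(\ell,\gamma(e)^{-1}z)$. Suppose that
\[
\II(\zeta;e\mid x)\approx0,\qquad\II(\zeta';e\mid y)\approx0,
\]
and that $\ii(\ell\mid x)\geq\alpha$ with high probability. Then $\HH(z\mid x,\ell)\geq m-o(1)$.
\end{proposition}

Take the square of Proposition \ref{prop:square}, and let $\ell=\ell(r_0)$. Both $\gamma(e_1)$ and $\gamma(e_1')$ lie in $K_\ell$, so
\[
\gamma(r_0)K_\ell=\gamma(e_1)\gamma(r_1)K_\ell,\qquad\gamma(r_0)^{-1}K_\ell=\gamma(e_1')\gamma(r_1)^{-1}K_\ell .
\]
Thus $\gamma(e_1)^{-1}$ takes the starting flag of $r_0$ to that of $r_1$, and $\gamma(e_1')^{-1}$ does the same for the ending flags. By \eqref{eq:corners} and Lemma \ref{lem:extremal}, Proposition \ref{prop:flags} applies to $e_1$ with the starting flag of $r_0$. It also applies to $e_1'$ with the ending flag of $r_0$. Adding the entropy of the prime to that of the flag, we get
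\[
\HH(r_0\mid x_0)\geq\alpha+m-o(1),\qquad\HH(r_0\mid x_0')\geq\alpha+m-o(1).
\]
But $\Psi(r_0)\leq2h+o(1)\leq2m+o(1)$ by \eqref{eq:hm}. This contradiction proves Theorem \ref{thm:small}.\qed

\subsection{Proof that Theorem \ref{thm:refined} implies Theorem \ref{thm:main} and Corollary \ref{cor:selfdual}}
If $q$ is powerful, then $q/q_0\geq q^{1/2}$. This gives Corollary \ref{cor:selfdual} for powerful $q$. Theorem \ref{thm:main} follows, since $C^1(X)$ is dense in $C(X)$ and $|D_f(\phi)|\leq2\|\phi\|_\infty$.

It remains to see that a self-dual newform has powerful level. Its transfer to $\GL_n$ is self-dual and cuspidal. As $n$ is odd, the local Langlands parameters are orthogonal \cite[Theorems 1.4.1 and 1.4.2]{Ar}. Suppose that one of them has conductor exponent one. If inertia acted nontrivially, its invariants would have codimension one, and the determinant would be ramified. The determinant is trivial, so inertia acts trivially and the monodromy operator has rank one. This is impossible, because elements of $\mathfrak{so}_n(\C)$ have even rank.\qed

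\subsection{Technical arguments}\label{sec:technical}
Call a subgroup of $G(\Q)$ \emph{small} if it is not Zariski dense in $G$. Each element of $G(\Q)$ has a primitive representative in $\OO$, unique up to sign. Its \emph{height} is the largest absolute value of the coordinates of this representative in a fixed basis of $\OO$.

\begin{lemma}\label{lem:subgroups}
The Zariski closure of a small subgroup has $O(1)$ components. Its identity component is either trivial, or a maximal torus with rational points $\kk^\times/\Q^\times$ for a subfield $\kk\subset B$ of degree $n$.
\end{lemma}

\begin{proof}
Finite subgroups of $G(\Q)\subset\GL_{n^2}(\Q)$ have bounded order. Suppose then that the identity component $\mathcal H$ is nontrivial. It is reductive, because $B$ has no nonzero nilpotent element. So it contains a nontrivial $\Q$-torus, which lies in the maximal torus $\mathcal T$ attached to some field $\kk$.

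The Galois group permutes the $n$ embeddings of $\kk$ transitively, so its image contains an $n$-cycle. Since $n$ is prime, the character group of $\mathcal T$ is irreducible over $\Q$. Hence $\mathcal T\subset\mathcal H$. The roots of $\mathcal H$ define a Galois-invariant equivalence relation on the embeddings. Since $n$ is prime and $\mathcal H\neq G$, its classes are singletons. Thus $\mathcal H=\mathcal T$, which has index $n!$ in its normalizer.
\end{proof}

Fix an integer $t\geq1$; implied constants may now depend on $t$. A \emph{zigzag} $\omega$ from $x$ to $x'$ is a path of $2t$ edges $e_1,\dots,e_{2t}$, traversed alternately forwards and backwards. We put
\[
\gamma(\omega)=\gamma(e_1)\gamma(e_2)^{-1}\cdots\gamma(e_{2t-1})\gamma(e_{2t})^{-1}.
\]
This element is bounded in $G(\R)$ and has height $L^{O(1)}$.

\begin{lemma}\label{lem:count}
The number of zigzags from $x$ to $x'$ for which $\gamma(\omega)$ lies in a given coset of a small subgroup is $O(L^{t(\kappa+1)})$.
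\end{lemma}

\begin{proof}
By Lemma \ref{lem:subgroups}, we may assume that the subgroup is $\kk^\times/\Q^\times$. Fix the sequence of primes $\ell_i=\ell(e_i)$. We claim that $\gamma(\omega)$ then takes $O(1)$ values in the coset. The quotient of two such values has a primitive representative that is an algebraic integer of $\kk$. Its norm is, up to sign, a product of bounded powers of the $\ell_i$, so it generates one of $O(1)$ ideals. Its conjugates have comparable absolute values, because it is bounded in $G(\R)$. Two such generators of the same ideal therefore differ by a unit with bounded conjugates, and there are $O(1)$ such units. This proves the claim.

Now fix $\gamma(\omega)$ as well. The zigzag lifts to a sequence of tiles from $C_x$ to $\gamma(\omega)C_{x'}$, and is determined up to $O(1)$ possibilities by their finite parts. A prime $\ell$ that occurs $j$ times contributes a path of $j$ steps in $G(\Q_\ell)/K_\ell$ with prescribed ends. If $j=1$ there is at most one such path. In general the number of paths is a matrix entry of a product of $j$ operators $A_\ell$ or $A_\ell^*$, so it is $O(L^{j\kappa/2})$.

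Finally, sum over the primes. A prime occurring once contributes $O(L)$, and one occurring $j\geq2$ times contributes $O(L^{1+j\kappa/2})$. Both are $O(L^{j(\kappa+1)/2})$, and the multiplicities $j$ add up to $2t$.
\end{proof}

\begin{lemma}\label{lem:sieve}
There is $\eps_0>0$, depending only on $n$, with the following property. Let $\nu$ be a probability measure on the elements of $G(\Q)$ of height $L^{O(1)}$, which gives mass at most $1/L$ to each coset of each small subgroup. Let $\nu_\ell$ be the image in $G(\F_\ell)$ of the restriction of $\nu$ to $K_\ell$. Then for all but $O(L^{\alpha/2})$ primes $\ell\in\PP$, each coset of each proper subgroup of $G(\F_\ell)$ has $\nu_\ell$-mass at most $L^{-\eps_0}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:subgroups}, strictly increasing chains of Zariski closures of small subgroups have fewer than $N=N(n)$ terms. Let $\gamma_0,\dots,\gamma_N$ be independent with law $\nu$. As long as the elements $\gamma_0^{-1}\gamma_i$ with $i<j$ generate a small subgroup, $\gamma_0^{-1}\gamma_j$ lies outside its Zariski closure with probability at least $1-1/L$. So with probability $1-O(1/L)$, the $\gamma_0^{-1}\gamma_i$ generate a Zariski-dense subgroup.

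Fix such a tuple, and let $\beta_1,\dots,\beta_N\in\OO$ be the primitive representatives of the $\gamma_0^{-1}\gamma_i$. For $\beta\in B$, let $\beta^{[D]}\in\Q^r$ be the vector of all monomials of degree $D$ in the coordinates of $\beta$, with $D$ as in (G2). Left multiplication by $B^\times$ acts linearly on these vectors. Consider the span of the vectors $w^{[D]}$, where $w$ runs over words of length at most $j$ in the $\beta_i$. It grows strictly with $j$ until it is invariant under all the $\beta_i$. At that point it is invariant under $B^\times$ by density, and so equals $\Q^r$.

Hence there are $r$ words of length at most $r$ whose vectors have a nonzero determinant. This determinant is an integer of size $L^{O(1)}$. If all the $\gamma_i$ lie in $K_\ell$ and reduce into a single coset of a proper subgroup, then $\ell$ divides the determinant, by (G2). This happens for only $O(1)$ primes $\ell\geq L$.

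On the other hand, for each prime at which the conclusion fails, this event has probability at least $L^{-(N+1)\eps_0}$. Take $\eps_0=\alpha/(2N+2)$. Averaging over the Zariski-dense tuples, we see that the number of such primes, multiplied by $L^{-\alpha/2}-O(1/L)$, is $O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flags}]
Suppose that the conclusion fails. Then there is a fixed $\eps>0$ such that, along a subsequence, $\ii(z\mid x,\ell)\leq m-\eps$ with probability at least $\eps$. Define
\[
\xi(x,\ell,z)=\begin{cases}\Prob(x,\ell,z)^{1/2}&\text{if }\ii(\ell\mid x)\geq\alpha\text{ and }\ii(z\mid x,\ell)\leq m-\eps,\\0&\text{otherwise,}\end{cases}
\]
and let $\xi'$ be the square root of the law of $(y,\zeta')$. Both vectors have norm at most $1$. For an edge in the support of $e$, put
\[
w(e)=\frac{\Prob(e)}{\sqrt{\Prob(x)\Prob(y)}}=L^{-(\ii(e\mid x)+\ii(e\mid y))/2}
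\]
if this is at most $L^{-h+1/4}$. Put $w(e)=0$ in all other cases. By Lemma \ref{lem:extremal}, we have $w(e)\neq0$ with high probability. Define an operator $\mathcal A$ by
\[
(\mathcal A\xi)(y,\ell,z')=\sum_{\substack{e:x\to y\\ \ell(e)\neq\ell}}w(e)\,\xi(x,\ell,\gamma(e)z').
\]

\emph{A lower bound.} The event $\mathcal G$ that $w(e)\xi(x,\zeta)\neq0$ has probability at least $\eps-o(1)$. We have $\Prob(\zeta\mid e)=\Prob(\zeta'\mid e)$, so our hypotheses and \eqref{eq:info} give
\[
\langle\mathcal A\xi,\xi'\rangle\geq\EE\Bigl[1_{\mathcal G}\frac{\sqrt{\Prob(\zeta\mid x)\Prob(\zeta'\mid y)}}{\Prob(\zeta\mid e)}\Bigr]\geq L^{-o(1)}.
\]
By the spectral theorem, for each fixed $t$,
\begin{equation}\label{eq:lower}
\langle(\mathcal A^*\mathcal A)^t\xi,\xi\rangle\geq\|\mathcal A\xi\|^{2t}\geq L^{-o(1)}.
\end{equation}

\emph{An upper bound.} Write $\xi(x,\ell,\cdot)=\Prob(x)^{1/2}\xi_{x,\ell}$. Then
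\begin{equation}\label{eq:xi}
\sum_\ell\|\xi_{x,\ell}\|^2\leq1,\qquad\|\xi_{x,\ell}\|^2\leq L^{-\alpha},
\end{equation}
and $\xi_{x,\ell}$ is supported on at most $L^{m-\eps}$ flags. Its projection to the constant functions on $\Fl_\ell$ therefore has norm $O(L^{-\eps/2}\|\xi_{x,\ell}\|)$.

Give a zigzag $\omega$ from $x$ to $x'$ the weight
\[
W(\omega)=\sqrt{\Prob(x)\Prob(x')}\,\prod_{i=1}^{2t}w(e_i).
\]
This is at most the probability of $\omega$ in the Markov chain of $2t$ copies of $e$, so $\sum_\omega W(\omega)\leq1$. Expanding the operator gives
\begin{equation}\label{eq:expand}
\langle(\mathcal A^*\mathcal A)^t\xi,\xi\rangle=\sum_{x,x'}\ \sum_{\ell\in\PP}\ \sum_{\substack{\omega:x\to x'\\ \text{with no edge at }\ell}}W(\omega)\,\langle\gamma(\omega)\xi_{x',\ell},\xi_{x,\ell}\rangle .
\end{equation}
Let $W_{x,x'}$ be the total weight of the zigzags from $x$ to $x'$. When it is positive, let $\nu_{x,x'}$ be the law of $\gamma(\omega)$ under the normalized weights. By \eqref{eq:xi}, the pair $(x,x')$ contributes at most $W_{x,x'}$ to \eqref{eq:expand}.

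Suppose first that $\nu_{x,x'}$ gives mass exceeding $1/L$ to a coset of a small subgroup. Every zigzag has weight at most $L^{2t(-h+1/4)}=L^{-t(\kappa+3/2)}$. So Lemma \ref{lem:count} gives $W_{x,x'}\ll L^{1-t/2}$. Since $|\XX|=L^{O(1)}$, with an exponent independent of $t$, we can fix $t$ so large that all such pairs together contribute $O(1/L)$.

For any other pair, apply Lemma \ref{lem:sieve} to $\nu_{x,x'}$. By \eqref{eq:xi}, the exceptional primes contribute $O(L^{-\alpha/2}W_{x,x'})$. At each remaining prime, (G1) applies to the reduction of the normalized measure on the zigzags with no edge at $\ell$. Treating the constant functions and their orthogonal complement separately, we find that the innermost sum in \eqref{eq:expand} is
\[
\ll W_{x,x'}\,(L^{-\eps}+L^{-\delta_0})\,\|\xi_{x,\ell}\|\,\|\xi_{x',\ell}\|.
\]
Summing over $\ell$ by Cauchy--Schwarz, and then over the pairs, we obtain
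\[
\langle(\mathcal A^*\mathcal A)^t\xi,\xi\rangle\ll L^{-1}+L^{-\alpha/2}+L^{-\eps}+L^{-\delta_0}.
\]
This contradicts \eqref{eq:lower}.
\end{proof}

\end{document}
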